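# Generic cusp forms over function fields are tempered at unramified places: a proof by counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Ramanujan theorem of Ciubotaru and Harris for every semisimple group, without their hypothesis of a tempered place. The proof combines a counting identity with a bound for an exponential sum. It uses neither the classification of unitary representations nor categorical traces.

## 1. Introduction

Let $G$ be a connected semisimple group over a global function field $K$, and let $\pi$ be a complex cuspidal automorphic representation of $G$. Call a place $w$ *unramified* if $G$ is unramified over $K_w$ and $\pi_w$ has a nonzero vector fixed by a hyperspecial subgroup.

**Theorem 1.** *If $\pi_v$ is generic at one unramified place $v$, then $\pi_w$ is tempered at every unramified place $w$.*

The hypothesis is stable under $\operatorname{Aut}(\mathbb C)$, so the conclusion holds for every complex embedding of a field of definition of $\pi$.

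**Previous results.** The Ramanujan conjecture for $GL_n$ is due to Drinfeld and L. Lafforgue [La1]. Lomelí [Lo] treats globally generic representations of unitary groups. Sawin and Templier [ST] treat split groups under supercuspidality and base change hypotheses.

The main theorem of Ciubotaru and Harris [CH, Theorem 5.4] is Theorem 1 with three more hypotheses: $G$ is absolutely simple, $G$ is not an odd unitary group at $v$, and some $\pi_u$ is tempered. Their argument inspects the classification of the generic spherical unitary dual case by case. Its local step, as stated in the arXiv version, fails for some non-real Satake parameters (§7), so shortening that step would not give a proof.

OpenAI [OAI] obtains Theorem 1 for split adjoint absolutely simple groups from a stronger Ramanujan–Arthur decomposition for split groups. That proof uses derived Satake, categorical traces, central sheaves with their Wakimoto filtrations, and amplitude estimates for equivariant dg modules.

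**What is new.** We cover all semisimple groups, including non-split ones, and replace the classification and the categorical machinery by two numerical statements about the Iwahori translation operators $\theta_\lambda$.

- The trace of $\theta_\lambda^n$ over $\mathbb F_q$ equals a twisted trace of $\theta_\lambda$ over $\mathbb F_{q^n}$ (Proposition 6).
- After inserting a multiplier that kills the non-generic spectrum, the twisted trace is $O_\lambda(q^{Cn})$, with $C$ independent of $\lambda$ (Proposition 8).

Together they bound each generic eigenvalue $\chi(\lambda)$ independently of $\lambda$, which forces $\chi$ to be unitary. We do not address the Arthur-type theorems of [CH] and [OAI].

Induction on Levi subgroups, translation traces, and their comparison with Frobenius traces through Lang's theorem already appear in [OAI]. That comparison goes back to Ihara and Kottwitz [Ko]. Constant field extension as an amplifier comes from [ST]. Exactness of Whittaker averaging is used in [FR].

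## 2. Setup and first reductions

Let $k=\mathbb F_q$ be the constant field of $K$. Put $Q=q^n$, $k_n=\mathbb F_Q$, $K_n=K\otimes k_n$ and $\breve K=K\otimes\bar k$. Write $\mathbb A_n$ and $\breve{\mathbb A}$ for their adeles, $\mathbb A=\mathbb A_1$, and $\sigma$ for Frobenius.

Fix a uniformizer $\varpi$ at $v$. Weil restriction of a reductive special fibre gives a semisimple group $H/k$ with
$$G(K_v\otimes_k k_n)=H(k_n((\varpi))).$$
Fix a Borel pair of $H$. It determines an Iwahori subgroup $I$ and a maximal torus $T_0\subset G_{K_v}$. Let $\Lambda$ be the lattice of $K_v$-rational cocharacters of $T_0$, and $W$ the relative Weyl group. A character $\chi:\Lambda\to\mathbb C^\times$ defines an unramified principal series $\operatorname{PS}(\chi)$.

In $\mathbb C[\mathbf q^{\pm1}][\Lambda]$, with basis $\theta_\mu$, put
$$D=\prod_\beta\bigl(1-\epsilon_\beta\,\mathbf q^{-|\beta|}\theta_{\Sigma\beta}\bigr).$$
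Here $\beta$ runs over the $\sigma$-orbits of coroots of $H$, and $\Sigma\beta$ is the sum of the orbit. The sign $\epsilon_\beta$ is $-1$ if the members of $\beta$ are sums of two $\sigma$-conjugate coroots, and $1$ otherwise. Thus $D(q,\chi)$ is the determinant of $1-q_v^{-1}\operatorname{Ad}(s)$ on $\hat{\mathfrak g}/\hat{\mathfrak t}$, where $s$ is the Satake parameter. We use two classical facts.

**(L1)** If a spherical constituent of $\operatorname{PS}(\chi)$ is generic, then $D(q,\chi)\ne0$. This follows from the Casselman–Shalika formula; see [Li, Theorem 2.2] and [Luo, Theorem C].

**(L2)** If $H$ is adjoint and $D(q,\chi)\ne0$, then $\operatorname{PS}(\chi)$ is irreducible [Ka].

Call $\chi$ *bad* if $D(q,\chi)\neq0$ and $\chi$ is not unitary.

**Theorem 2.** *Let $G$ be simply connected and unramified at $v$. If $\chi$ is bad, no constituent of $\operatorname{PS}(\chi)$ embeds in $L^2(G(K)\backslash G(\mathbb A))$.*

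*Proof that Theorem 2 implies Theorem 1.* Cusp forms are bounded, so they pull back to square-integrable forms on the simply connected cover. By (L1) and Theorem 2, the character attached to $\pi_v$ is unitary on a sublattice of finite index. Hence it is unitary.

We pass to $w$ as in [ST, Theorem 11.7]. Fix $\iota:\bar{\mathbb Q}_\ell\cong\mathbb C$. By [La2, Théorème 12.3], there is a Galois representation into ${}^LG(\bar{\mathbb Q}_\ell)$, unramified at $v$, at $w$ and almost everywhere, whose Frobenius classes are the Satake parameters of $\pi$. Compose it with a faithful representation. Each irreducible constituent is $\iota$-pure, by [La1, Théorème VII.6] applied after a twist. Its weight is zero, as one sees at $v$. So the Satake parameter at $w$ is compact, and $\pi_w$ is tempered. ∎

From now on $G$ is simply connected.

**Hecke algebras.** Fix an even integer $N$ divisible by the order of $\sigma$ on the roots of $H$ and by the order of the automorphism group of the root system of $G$. *Except in §3, we take $n\equiv1\pmod N$.*

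The Iwahori–Hecke algebras of the groups $H(k_n((\varpi)))$, with $\operatorname{vol}(I)=1$, are then the specializations $\mathbf q=Q$ of one algebra $\mathbb H$. Write $f_n$ for the specialization of $f\in\mathbb H$. By Bernstein's presentation [Lu], $\mathbb H$ contains $\mathbb C[\mathbf q^{\pm1}][\Lambda]$ and is finite over its centre $Z=\mathbb C[\mathbf q^{\pm1}][\Lambda]^W$. For dominant $\lambda$,
$$\theta_\lambda=\mathbf q^{-d_\lambda/2}\,1_{I\varpi^\lambda I},\qquad d_\lambda=\dim (I\varpi^\lambda I/I).$$
For a hyperspecial parahoric $P\supset I$, the elements
$$\mathbf 1_P=\sum_{w\in W_P}1_{IwI},\qquad \mathbf s_P=\sum_{w\in W_P}\frac{\operatorname{sgn}(w)}{\operatorname{vol}(IwI)}1_{IwI}$$
are multiples of the trivial and sign idempotents of its finite Hecke algebra.

**Lemma 3.** *Let $M$ be a simple $\mathbb H$-module with central character $(q,\chi)$, where $D(q,\chi)\neq0$. Then $\mathbf 1_PM\ne0$ and $\mathbf s_{P'}M\ne0$ for some $P,P'$. Every element of $W\chi$ is a weight of $\Lambda$ on $M$.*

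*Proof.* Extend $\chi$ to $\Lambda_{\rm ad}$. By (L2), the principal series module $\tilde M$ for $H_{\rm ad}$ is simple. The Hecke algebra of $H_{\rm ad}$ is obtained by adjoining length-zero elements, which permute the hyperspecial parahorics. By Clifford theory, $\tilde M$ is a direct sum of conjugates of $M$, and $\tilde M=\sum_{\mu\in\Lambda_{\rm ad}}\theta_\mu M$. Both claims follow, since $\tilde M$ has weights $W\chi$ and restricts to the regular representation of the finite Hecke algebra. ∎

**Traces.** Choose a smooth affine model $\mathcal G$ of $G$ over the curve, with connected fibres and level $I$ at $v$. By dilatation, the level away from $v$ can be made arbitrarily small. Let $U_n$ and $\breve U$ be its groups of integral adelic points.

Let $Y=\operatorname{Bun}_{\mathcal G}$. By Lang's theorem and the vanishing of $H^1(K_n,G)$ [Ha], $Y(k_n)$ is the groupoid $G(K_n)\backslash G(\mathbb A_n)/U_n$. Let $Y_n$ be its set of isomorphism classes, and $a(x)$ the order of the automorphism group of $x$. For a test function $f$ at $v$, put
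$$\mathsf K_f(x,y)=\sum_{\gamma\in G(K_n)}(f\otimes1_{U_n^v})(x^{-1}\gamma y).$$
If $f$ is $I$-biinvariant, put
$$\operatorname{Tr}_n(f)=\sum_{x\in Y_n}\frac{\mathsf K_f(x,\sigma x)}{a(x)}.$$
In particular, $\operatorname{Tr}_1(f)=\sum_x\langle fe_x,e_x\rangle$, where the $e_x$ are the normalized delta functions in $L^2(Y_1)$.

## 3. Reduction theory

Choose a closed embedding $\mathcal G\subset GL(\mathcal V)$ such that $Y\to\operatorname{Bun}_{GL(\mathcal V)}$ is of finite type [AH, §2]. Let $h(x)$ be the largest minus the smallest Harder–Narasimhan slope of the bundle $x\mathcal V$. Each open substack $\{h\le R\}$ is of finite type.

For an adele $g$, let $|g|$ be the least degree of an effective divisor $E$ with $\mathcal V(-E)\subset g\mathcal V\subset\mathcal V(E)$. Let $F_x^t$ be the generic fibre of the part of $x\mathcal V$ of slopes $\ge t$. Functoriality of the slope filtration gives
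$$F_x^{t+|g|}\subset F_{xg}^t\subset F_x^{t-|g|},\qquad |h(xg)-h(x)|\le2|g|.\tag{1}$$

We need Siegel sets with constants independent of $n$.

**Lemma 4.** *There are $e$ and $c$ such that, for $n=1$ and for every multiple $n$ of $e$, each $x\in G(\mathbb A_n)$ has the form $\gamma\varpi^\mu g$ with $\gamma\in G(K_n)$ and $|g|\le c$. Here $\mu$ is a cocharacter of a fixed maximal split torus over $K$, respectively $K_e$.*

*Proof.* The case $n=1$ is classical [Sp]. For the other case we follow the classical proof. "Bounded" means independently of $n$ and $x$.

By Steinberg's theorem, $G_{\breve K}$ is quasi-split. Choose $e$ so that $G_{K_e}$ has a Borel subgroup $B=B_uT$ and the splitting field of $T$ has constant field $k_e$. The Iwasawa decomposition, for parahorics that stay special over unramified extensions, writes every adele as $bg$ with $b\in B(\mathbb A_n)$ and $|g|\le c_0$.

Let $\deg$ be $\log_Q$ of the idelic norm. Among such expressions $\gamma x=bg$ with $\gamma\in G(K_n)$, choose one maximizing $\deg 2\rho(b)$. A maximum exists because, up to a bounded error, this integer is the degree of a subbundle of the adjoint bundle of $x$.

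We claim that $\deg\alpha(b)$ is bounded below for each simple relative root $\alpha$. The corresponding Levi subgroup $M$ has adjoint group a Weil restriction of $PGL_2$ or $PU_3$. So $b$ defines a bundle $\mathcal W$ of rank two on a fixed curve $X'$, or a hermitian bundle of rank three on a double cover of $X'$. After twisting, its degree is bounded.

Then $\mathcal W$ has a line subbundle of degree bounded below, isotropic in the hermitian case. In rank two this is Riemann–Roch. In the hermitian case, take a divisor $E$ of degree $d$ on $X'$. Isotropy imposes $2d+O(1)$ quadratic equations on $H^0(\mathcal W(E))$, whose dimension is at least $6d-O(1)$. Chevalley–Warning gives a nonzero solution for some bounded $d$.

Since $M(K_n)$ is transitive on these lines, we obtain another expression $\gamma'x=b'g'$ with $\deg\alpha(b')$ bounded below. Characters of $M$ have the same degree on $b$ and $b'$, up to a bounded error. Modulo these characters, $\rho$ is a positive multiple of $\alpha$. Maximality proves the claim.

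Write $b=ut$. As $T$ is an induced torus, Riemann–Roch lets us modify $\gamma$ so that $t$ is $\varpi^\mu$ times a bounded element. By the claim we may take $\mu$ antidominant. Riemann–Roch also makes $u$ bounded after left multiplication by $B_u(K_n)$. Then $\varpi^{-\mu}u\varpi^\mu$ is bounded too. ∎

**Corollary 5.** *There are constants $m$ and $c'$ with the following properties.*

1. *$\#\{x\in Y_1:h(x)\le R\}$ grows at most polynomially in $R$.*
2. *$\#\{x\in Y_n:h(x)\le R\}\ll_R Q^m$ for all $n$.*
3. *Let $x\in G(\breve{\mathbb A})/\breve U$ satisfy $h(x)>c'(r+1)$. Then some proper parabolic subgroup of $G_{\breve K}$ is normalized by every $\phi\in G(\breve K)\rtimes\langle\sigma\rangle$ with $|x^{-1}\phi(x)|\le r$.*

*Proof.* In a basis of weight vectors, $\varpi^\mu\mathcal V$ is a bounded modification of a sum of line bundles of degrees $-\deg(v)\langle\xi,\mu\rangle$, where $\xi$ runs over the weights. Thus $h\le R$ allows only polynomially many $\mu$ in Lemma 4.

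A coset $gU_n$ with $|g|\le c$ is determined by a divisor of degree at most $c$ and a subspace of a $k_n$-vector space of bounded dimension. This proves part 1, and part 2 when $e\mid n$. In general, the fibres of $Y_n\to Y_{ne}$ over $\{h\le R\}$ are bounded. Indeed, by Lang's theorem a point has at most $|\pi_0\operatorname{Aut}|$ forms. Part 2 follows after enlarging $m$.

For part 3, increase $r$ by a sufficiently large constant. There is a $t$ such that $F_x^t$ is nonzero and proper and no slope lies in $[t-r,t+r]$. By (1), each $\phi$ preserves $F_x^t$. The same comparison, applied to Lemma 4, shows that $\gamma^{-1}F_x^t$ is the sum of the weight spaces on which $\mu$ lies below a threshold. Its reduced stabilizer contains a Borel subgroup. It is not all of $G$, because it acts nontrivially on the determinant of this subspace. ∎

## 4. The counting identity

Call $\lambda\in\Lambda$ *elliptic* if it is strictly dominant and $\langle\xi,\lambda\rangle\ne0$ for every nonzero $K_v$-rational character $\xi$ of $T_0$ that is a sum of distinct roots. This removes finitely many hyperplanes from the dominant cone.

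**Proposition 6.** *For elliptic $\lambda$ and $n\equiv1\pmod N$,*
$$\operatorname{Tr}_1(\theta_{n\lambda})=\operatorname{Tr}_n(\theta_\lambda).$$
*The two sums are supported on $h\le c_\lambda n$ and $h\le c_\lambda$ respectively.*

*Proof.* For $x,y\in G(\breve{\mathbb A})/\breve U$, write $x\xrightarrow{\mu}y$ if $x^{-1}y\subset\breve U\varpi^\mu\breve U$. Lengths of dominant translations add. So a chain $x\xrightarrow{\mu}y\xrightarrow{\mu'}y'$ with $\mu,\mu'$ dominant gives $x\xrightarrow{\mu+\mu'}y'$, and its endpoints determine $y$.

Consider triples $(x,\gamma,\phi)$ with
$$\gamma\in G(\breve K),\qquad\phi\in G(\breve K)\sigma,\qquad\gamma\phi=\phi\gamma,\qquad x\xrightarrow{n\lambda}\gamma x.$$

*Step 1: the centralizer is an anisotropic torus.* Every element of $\breve I\varpi^{n\lambda}\breve I$ is $\breve I$-conjugate to $\varpi^{n\lambda}$ times an integral element of $T_0$. To see this, write it as $u^+tu^-$ using the Iwahori factorization. Conjugating by $u^+$ and refactoring makes $u^+$ deeper, since $\lambda$ is regular. The same holds for $u^-$, and the process converges.

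Choose a representative $g$ of $x$ for which $g_v^{-1}\gamma g_v$ has this form. Then $T=Z_G(\gamma)$ is a maximal torus. Conjugation by $\phi$ descends $T$ to $K$. This structure depends only on $\gamma$, which determines $\phi$ up to $T(\breve K)$.

Since $\lambda$ is regular and $\sigma$-fixed, $g_v^{-1}\phi g_v$ lies in $T_0\sigma$. Hence $\operatorname{Ad}(g_v):T_0\to T$ is defined over $K_v$. Put
$$\tau=g_v\varpi^\lambda g_v^{-1}\in T(K_v)\subset T(\mathbb A).$$
The valuation of $\gamma$ at $v$ determines $\tau$, and $\gamma x=\tau^nx$.

No proper parabolic subgroup is normalized by both $\gamma$ and $\phi$. Such a subgroup would contain $T$, and the sum $\xi$ of the roots in its unipotent radical would be a nonzero $K$-rational character. As $\xi(\gamma)$ is a unit away from $v$, the product formula would give $\langle\xi,\lambda\rangle=0$, contrary to ellipticity. In particular, $T$ is anisotropic over $K$.

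*Step 2: Lang's theorem.* Let $K'/K$ be the splitting field of $T$. Its degree divides $N$. Over $K'$, the element $\tau$ is a tuple of ideles, each of degree zero because $T$ is anisotropic. Apply Lang's theorem over $k$, first to the Jacobian of $K'$ and then to its local unit groups. After extending constants to $\bar k$, each of these ideles becomes a principal idele times an element $\sigma(s)s^{-1}$. Taking the norm to $T$ and then a power gives
$$\tau^N=\delta\,\phi(s)s^{-1},\qquad \delta\in T(\breve K),\quad s\in T(\breve{\mathbb A}).$$

Let $\mathcal P_j$ be the groupoid of triples with $\phi x=\tau^jx$, modulo $G(\breve K)$. Fix one $\gamma$ in each conjugacy class that occurs, and choose $\delta,s$ for it. The maps
$$(x,\phi)\mapsto(x,\gamma\phi),\qquad (x,\phi)\mapsto(sx,\delta\phi)$$
are invertible and commute with $T(\breve K)$. They give equivalences $\mathcal P_j\simeq\mathcal P_{j+n}$ and $\mathcal P_j\simeq\mathcal P_{j+N}$. Since $n\equiv1\pmod N$, we get $\mathcal P_0\simeq\mathcal P_1$.

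*Step 3: counting.* We weight objects by $1/|\operatorname{Aut}|$. By descent, the pairs $(x,\Phi)$ with $\Phi\in G(\breve K)\sigma^i$ and $\Phi x=x$ form the groupoid $Y(k_i)$. Taking $i=1$ gives
$$\#\mathcal P_0=q^{nd_\lambda/2}\operatorname{Tr}_1(\theta_{n\lambda}).$$

For a triple in $\mathcal P_1$, put $\Phi=\gamma^{-1}\phi^n$. Then $\Phi$ fixes $x$ and commutes with $\phi$, and $x\xrightarrow{\lambda}\phi x$. Conversely, given such $(x,\phi,\Phi)$, put $\gamma=\phi^n\Phi^{-1}$. The chain $x,\phi x,\dots,\phi^nx$ shows that $x\xrightarrow{n\lambda}\gamma x$. Uniqueness of intermediate points gives $\phi x=\tau x$. After normalizing $\Phi=\sigma^n$, we have $\phi=b\sigma$ with $b\in G(K_n)$. Hence
$$\#\mathcal P_1=Q^{d_\lambda/2}\operatorname{Tr}_n(\theta_\lambda).$$

The support bounds follow from Step 1 and Corollary 5(3), applied to $\gamma,\phi$ on $\mathcal P_0$ and to $\phi,\Phi$ on $\mathcal P_1$. ∎

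## 5. Square-root cancellation

Let $P,P'\supset I$ be hyperspecial parahorics in the loop group $LH$. Let $S$ be the pro-unipotent radical of $P'$. Choose a Borel subgroup of $P'/S$ opposite to $I/S$, and let $J\subset P'$ be the preimage of its unipotent radical. Choose a nondegenerate character $\psi:J\to\mathbb G_a$ over $k$. Using the trace and a nontrivial additive character of $k$, regard $\psi$ also as a character of $J(k_n)$.

The $J$-orbits on $LH/P$ are affine spaces. An orbit whose stabilizer lies in $\ker\psi$ carries an Artin–Schreier sheaf $\mathcal L$. We use the standard fact that **$\mathcal L$ is clean**: its $!$- and $*$-extensions to the orbit closure agree [BGMRR, §3]. This applies because, up to universal homeomorphism, $LH/P$ is a component of the affine Grassmannian of $H_{\rm ad}$ based at $P'$.

**Lemma 7.** *There is a constant $C_0$ with the following property. Let $f$ be a left $(J,\psi)$-equivariant, right $P$-invariant function on $H(k_n((\varpi)))$, supported on orbits of dimension at most $d$. For $h(x),h(y)\le R$,*
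$$|\mathsf K_f(x,y)|\ll_{d,R}\|f\|_\infty\,Q^{d/2+C_0}\sqrt{a(x)a(y)}.$$

*Proof.* There are finitely many such orbits. So we may assume that $f$ is the trace function of $\mathcal L$ on one orbit $JwP/P$ of dimension $d$.

Let $Y_S$ and $Y_P$ be the stacks obtained from $Y$ by changing the level at $v$. Let $\mathcal M$ classify a point of $Y_S$, a point of $Y_P$, and an isomorphism between them away from $v$ with relative position in $JwP$. Define $\overline{\mathcal M}$ using the closure of $JwP$. The projections
$$Y_S\xleftarrow{\ r\ }\mathcal M\xrightarrow{\ p\ }Y_P,$$
together with their extensions to $\overline{\mathcal M}$ and the sheaf $\mathcal L$, are smooth-locally products. The map $p$ is smooth of relative dimension $d+\dim H$. The map $r$ is affine, and its extension to $\overline{\mathcal M}$ is proper.

By cleanness and the Künneth formula, every constructible complex $\mathcal F$ on $Y_P$ satisfies
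$$r_!(p^*\mathcal F\otimes\mathcal L)=r_*(p^*\mathcal F\otimes\mathcal L).$$
By Artin's theorem on affine morphisms, this functor raises the top perverse degree by at most $d+\dim H$.

View $x$ in $Y_S$ and $y$ in $Y_P$, and let $d_x,d_y$ be the dimensions of their automorphism groups. Take $\mathcal F=y_!\bar{\mathbb Q}_\ell$. It is supported on a substack of dimension $-d_y$, in degrees at most $2d_y$. So it lies in perverse degrees at most $d_y$. Consequently the stalk at $x$ of its transform vanishes above degree
$$d_x+d_y+d+\dim H.$$

This stalk is $R\Gamma_c(\mathcal M_{x,y},\mathcal L)$, where $\mathcal M_{x,y}$ is the fibre of $(r,p)$. Its Frobenius trace is $\mathsf K_f(x,y)$. Its total dimension is bounded in terms of $d$ and $R$, because $(r,p)_!\mathcal L$ is constructible. Since $H^i_c$ has weights at most $i$ [De, Théorème 3.3.1],
$$|\mathsf K_f(x,y)|\ll_{d,R}Q^{(d_x+d_y+d+\dim H)/2}.$$

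Finally, an affine algebraic group of dimension $i$ has at least $(Q-1)^i$ points over $k_n$. Hence $Q^{d_x}\ll_R a(x)$ and $Q^{d_y}\ll_R [P(k_n):I(k_n)]\,a(y)$. The index is $Q^{O(1)}$. ∎

**Proposition 8.** *Suppose $D(q,\chi_0)\ne0$. There are $z\in DZ$ with $z(q,\chi_0)\ne0$ and a constant $C$ such that, for all dominant $\lambda$, all $R$, and $h(x),h(y)\le R$,*
$$|\mathsf K_{(z\theta_\lambda)_n}(x,y)|\ll_{\lambda,R}Q^C\sqrt{a(x)a(y)}.$$

*Proof.* Let $\mathfrak a_1$ and $\mathfrak a_2$ be the two-sided ideals of $\mathbb H$ generated by the $\mathbf s_{P'}$ and by the $\mathbf 1_P$ respectively. By Lemma 3, the finite $Z$-algebra $\mathbb H/\mathfrak a_i$ has zero fibre at $(q,\chi_0)$. Nakayama's lemma gives $z_i\in Z\cap\mathfrak a_i$ with $z_i(q,\chi_0)\ne0$.

Put $z=Dz_1z_2$. Then $z\theta_\lambda=Dz_1\theta_\lambda z_2$ is a finite sum of terms
$$b_1\mathbf s_{P'}b_2\,\theta_\lambda\,b_3\mathbf 1_Pb_4,$$
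with $b_i\in\mathbb H$ independent of $\lambda$. After specialization, the $b_i$ are supported on fixed double cosets and have $L^1$-norm $Q^{O(1)}$. Here and below, $O(1)$ is independent of $n$, $\lambda$ and $R$.

Let $e_\psi$ be the idempotent of $(J(k_n),\psi)$. Then
$$\mathbf s_{P'}=Q^{\dim J/S}\,1_I*e_\psi*1_I.$$
Indeed, by nondegeneracy the right side is killed by $1_I+1_{IsI}$ for each simple reflection $s$ of $P'$. So it is a multiple of $\mathbf s_{P'}$. Both sides take the value $1$ at the identity.

Each term is therefore $Q^{\dim J/S}\,b_1*f*b_4$, where $f=e_\psi*b_2\theta_\lambda b_3\mathbf 1_P$. This function satisfies $\|f\|_\infty\le Q^{-d_\lambda/2+O(1)}$ and is supported on orbits of dimension at most $d_\lambda+O(1)$. In Lemma 7 the two occurrences of $d_\lambda$ cancel, giving the required bound for $f$.

Convolution with $b_1$ and $b_4$ integrates $\mathsf K_f$ over bounded translates of $x$ and $y$. Such translations change $h$ by $O(1)$ and $a$ by a factor $Q^{O(1)}$, so the bound persists. ∎

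## 6. Proof of Theorem 2

We argue by induction on $\dim G$. The centre $Z_1=\mathbb C[\Lambda]^W$ acts on $L=L^2(Y_1)$ as a commutative $*$-algebra of bounded operators. The spectral theorem gives a decomposition into Hecke modules
$$L=L_0\oplus L_{\rm unit}\oplus L_{\rm bad}.$$
The summands correspond to the characters with $D=0$, the remaining unitary characters, and the bad characters. Every constituent of $\operatorname{PS}(\chi)$ has $I$-fixed vectors, so it suffices to show that $L_{\rm bad}=0$ at every level.

**Step 1: $L_{\rm bad}$ is finite-dimensional.** The discrete spectrum at fixed level is finite-dimensional [LL, Théorème 7.1.1]. Its complement is a sum of direct integrals of representations unitarily induced from discrete automorphic representations $\pi'$ of proper Levi subgroups $M$ [MW, Chapter VI].

Suppose such an induced representation has $I$-fixed vectors. Then $\pi'_v$ is a constituent of an unramified principal series of $M(K_v)$, with character $\chi$, and $Z_1$ acts through $\chi$. Suppose also that $D(q,\chi)\ne0$.

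The derived group $M'$ is simply connected and unramified at $v$, and its polynomial $D$ divides ours. Smooth forms in $\pi'$ restrict to square-integrable forms on $M'$. This is because $M'(K)\backslash M'(\mathbb A)$, thickened by a small compact open subgroup, is open in $M(K)\backslash M(\mathbb A)^1$. By induction, $\chi$ is unitary on the cocharacters of $M'$. It is also unitary on those of the centre of $M$. So $\chi$ is unitary, and $L_{\rm bad}$ lies in the discrete spectrum.

**Step 2: functions in $L_{\rm bad}$ decay exponentially.** Badness is an open condition, so the finitely many bad points of the spectrum are isolated. By Stone–Weierstrass and interpolation, some $\zeta\in Z_1$ equals $1$ at these points and has modulus at most $1/2$ on the rest of the spectrum. The projector $\Pi$ onto $L_{\rm bad}$ then satisfies $\|\Pi-\zeta^i\|\le2^{-i}$.

By (1), $\zeta^ie_x$ is supported on $h\le h(x)+O(i)$. The vectors $\Pi e_x$ span $L_{\rm bad}$. Thus, for some $\varepsilon>0$, every vector in $L_{\rm bad}$ has norm $O(2^{-\varepsilon R})$ on $\{h>R\}$.

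**Step 3: comparing traces.** Suppose $L_{\rm bad}\ne0$. Let $\chi$ run over its weights, with multiplicities $m_\chi>0$. Choose an elliptic $\lambda_0$ with $|\chi(\lambda_0)|\ne1$ for all of them. The set of weights is $W$-stable by Lemma 3, and $\sum_{w\in W}w\lambda_0=0$. So some weight $\chi_0$ has $|\chi_0(\lambda_0)|>1$. Take $z$ from Proposition 8.

Fix $\mu\in\Lambda$ and put $\lambda=j\lambda_0+\mu$. For large $j$, the cocharacter $\lambda$ and all exponents $\nu$ in
$$\varphi=z\theta_\lambda=\sum c_{i,\nu}\,\mathbf q^i\theta_\nu$$
are elliptic. Put $\varphi^{[n]}=\sum c_{i,\nu}\,q^{ni}\theta_{n\nu}$, an operator on $L$. Propositions 6 and 8 and Corollary 5(2) give, for large $n$,
$$\sum_{h(x)\le n^2}\langle\varphi^{[n]}e_x,e_x\rangle=\operatorname{Tr}_n(\varphi_n)\ll_\lambda q^{(C+m)n}.\tag{2}$$
We split the left side according to the three summands of $L$.

- **$L_0$ contributes zero.** Since $n$ is odd, $\epsilon_\beta^n=\epsilon_\beta$. Hence $D^{[n]}$, and therefore $\varphi^{[n]}$, is divisible by $D(q,\cdot)$, which kills $L_0$.

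- **$L_{\rm unit}$ contributes $O_\lambda(q^{C'n})$, with $C'$ depending only on $z$.** For $|u|>1$, the central operator $\prod_{w\in W}(u-\theta_{w\lambda})$ is invertible on $L_{\rm unit}$. So $\theta_\lambda$ has spectral radius at most $1$ there, and $\|\theta_\lambda^n\|\ll_\lambda q^n$. Also $\|z^{[n]}\|$ grows at most exponentially. By Corollary 5(1), the sum has polynomially many terms.

- **$L_{\rm bad}$ contributes $\operatorname{tr}(\varphi^{[n]}\mid L_{\rm bad})+o(1)$.** By Step 2, the omitted terms total $O(\|\varphi^{[n]}\|\,2^{-\varepsilon n^2})$, and $\|\varphi^{[n]}\|$ grows at most exponentially.

Thus (2) gives a constant $A$, **independent of $\lambda$**, such that
$$\sum_\chi m_\chi\,z(q^n,\chi^n)\,\chi(\lambda)^n\ll_\lambda A^n\qquad(n\equiv1\bmod N).\tag{3}$$

**Step 4: the contradiction.** If a finite sum satisfies $\sum c_it_i^n\ll A^n$ for $n\equiv1\pmod N$, then $\sum_{|t_i|>A}c_it_i=0$. This holds because its generating function $\sum c_it_i/(1-t_i^Nu)$ has no pole in $|u|<A^{-N}$.

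Expand $z$ into monomials in (3). For large $j$, the terms with $|t_i|>A$ are exactly those from weights with $|\chi(\lambda_0)|>1$. Therefore
$$\sum_{|\chi(\lambda_0)|>1}m_\chi\,z(q,\chi)\,\chi(\lambda_0)^j\,\chi(\mu)=0.$$
Let $\mu$ range over a finite set on which the distinct characters $\chi$ are linearly independent, and take $j$ large enough for all these $\mu$. We obtain $z(q,\chi_0)=0$, contradicting the choice of $z$. This proves Theorem 2, and with it Theorem 1. ∎

## 7. Why unitarity and integral weights do not suffice

Corollary 6.32(1) in the arXiv version of [CH] asserts that a generic unitary spherical representation of a split adjoint group is tempered if its Satake parameter has integral weights. Its proof replaces the parameter by its real part. The following example shows that the compact part matters.

Take $G=PGSp_6$ over a local field with residue field $\mathbb F_q$, so that $\hat G=\operatorname{Spin}_7$. In standard coordinates, $a=(1,1,0)$ and $b=(0,1,1)$ are cocharacters of $\hat G$. Put
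$$s_t=a(q^t)\,b(-1),\qquad 0\le t\le\tfrac12.$$

The roots take the values $-1$, $\pm q^{\pm t}$ and $-q^{\pm2t}$ on $s_t$, and never $q$. By (L2), the principal series is irreducible along this path, hence spherical and generic. It is hermitian, because $-1\in W$ carries $s_t$ to $\bar s_t^{-1}$. It is unitary at $t=0$, and so along the whole path by continuity.

At $t=1/2$, every eigenvalue of $s_t$ in an algebraic representation has the form $\pm q^{i/2}$ with $i\in\mathbb Z$. Nevertheless the representation is not tempered. Theorem 1 excludes it from the cuspidal spectrum by a global argument.

The generic corollary in [OAI] quotes the same criterion but does not need it: a nonzero nilpotent orbit in their decomposition already contradicts (L1).
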